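\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\exc}{exc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{lemma-definition}[theorem]{Lemma-Definition}
\newtheorem{construction}[theorem]{Construction}

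\title{Equidistribution of higher epsilon factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ over a finite field $\Fq$ of odd characteristic $p$. We study the constant in the functional equation of a random hypersurface section of $X$, with $q$ fixed and the degree tending to infinity. For $n$ odd and $q>(\ee\, n!\,p^n)^2$ we prove that its sign is equidistributed. This is the first case of a Chowla-type theorem for the epsilon factors of any self-dual $\ell$-adic complex of odd rank. For every $n$ we obtain the same results for the values of the discriminant. The proof groups together the hypersurfaces which define the same $1$-form. On such a family the epsilon factor splits into contributions from the zeros of the form, and a vanishing theorem for hyperplane arrangements yields cancellation.
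\end{abstract}

\tableofcontents

\section{Introduction}

An $\ell$-adic complex $K$ on a projective variety $Y/\Fq$ has an $L$-function, which is tied to that of the Verdier dual $DK$ by
$$L(Y,K,T)=\varepsilon(Y,K)\,T^{-\chi(Y,K)}\,L(Y,DK,1/T),\qquad \varepsilon(Y,K)=\det(-F\mid R\Gamma(Y_{\Fb},K))^{-1}.$$
If $K$ is self-dual, the \emph{epsilon factor} $\varepsilon(Y,K)$ is a power of $\sqrt q$ times a sign $\sgn(Y,K)$. For constant coefficients we write $\sgn(Y)$. This sign is $+1$ if $Y$ is smooth of odd dimension. If $Y$ is smooth of dimension $2r$, it records the parity of the order of the pole of the zeta function at $q^{-r}$. Conjecturally, this is the parity of the rank of the group of middle-dimensional cycles modulo numerical equivalence. For $r=0$ the sign is the M\"obius function.

The structure theory of epsilon factors rests on the principle that a $1$-form localises them. On curves this is Laumon's product formula \cite{Lau}, with its de Rham counterpart \cite{BBE}. In higher dimensions Patel \cite{Pat} localised the de Rham epsilon factor by means of one form, and Groechenig \cite{Gro} used several forms to allow a finite support and studied the variation in families. For $\ell$-adic results of this kind see \cite{Gui,Tak}.

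Our subject is the \emph{distribution} of higher-dimensional epsilon factors. Fix a smooth, geometrically connected, projective variety $X\subset\Pb^N_{\Fq}$ of dimension $n\geq 1$. Put $V_d=H^0(X,\Oo(d))$, and let $Y_f\subset X$ be the zero scheme of $f\in V_d$. For $d$ fixed and $q\to\infty$, the distribution of $\sgn(Y_f)$ is governed by monodromy \cite{KS,dJK}. For $q$ fixed and $d\to\infty$, Poonen's sieve \cite{Poo} gives the distribution of any fixed number of coefficients of the zeta function of $Y_f$; see \cite{BH}. The sign is out of its reach, being the last coefficient of a polynomial whose degree grows like $d^n$.

For $X=\Pb^n$ with $n$ and $q$ odd, $\sgn(Y_f)$ is, up to a constant, the quadratic character of the discriminant of $f$ \cite{Sai12}. Neither rescaling $f$ nor a linear change of coordinates alters it. As far as we know, its equidistribution for fixed $q$ has only been established for $n=1$, where much more is true. We write $\ee=2.718\ldots$ for Euler's number.

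\begin{theorem}[Sawin--Shusterman {\cite[Theorem 1.3]{SS1}}]
Let $q$ be a power of an odd prime $p$ with $q>(\ee kp)^2$, and let $h_1,\dots,h_k\in\Fq[T]$ be distinct. The average of $\mu(f+h_1)\cdots\mu(f+h_k)$ over monic $f$ of degree at most $d$ tends to $0$ as $d\to\infty$.
\end{theorem}

For the distribution of discriminants and further cancellation results in one variable, see \cite{CKS,SS2,ES,Ma}. Three questions arise in higher dimensions, always with $q$ fixed.
\begin{enumerate}
\item[(a)] Are the signs of even-dimensional hypersurfaces equidistributed?
\item[(b)] Does the analogue of Chowla's conjecture hold for epsilon factors, also with non-constant coefficients?
\item[(c)] Poonen computed the probability that the discriminant is non-zero. How are its non-zero values distributed?
\end{enumerate}
We answer them for odd $p$, under the hypothesis
\begin{equation}\tag{$*_k$}
q>(\ee\cdot k\cdot n!\cdot p^n)^2,
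\end{equation}
where $k$ is the number of hypersurfaces considered at once. The bound depends on $X$ only through its dimension. For $n=1$ it is the bound of Sawin--Shusterman.

\begin{theorem}\label{thm:sign}
Let $n$ and $p$ be odd, and assume $(*_1)$. Then
$$\lim_{d\to\infty}\frac{\#\{f\in V_d: Y_f\text{ is smooth and }\sgn(Y_f)=1\}}{\#\{f\in V_d: Y_f\text{ is smooth}\}}=\frac12 .$$
\end{theorem}

For $n=3$ one can take $q=3^{12}$, or $q=p^7$ with $p\geq 269$. Over such fields, the Tate conjecture therefore rules out a Noether--Lefschetz theorem holding with density one.

\begin{corollary}\label{cor:NL}
Let $p$ be odd and $q>(6\ee p^3)^2$. As $d\to\infty$, half of the smooth surfaces of degree $d$ in $\Pb^3_{\Fq}$ have a zeta function with a pole of even order at $1/q$. Each of these has Picard number at least $2$ over $\Fq$, or an infinite Brauer group.
\end{corollary}

To state the answer to (b), let $K\in D^b_c(X,\Ql)$. We call $K$ \emph{self-dual} if $DK\simeq K(\alpha)[2\beta]$ for some integers $\alpha,\beta$. Its \emph{rank} is the Euler characteristic of its generic stalk. We call $f$ \emph{transversal} if $Y_f$ is smooth and its non-zero conormal vectors avoid the singular support of $K$. No restriction is placed on the ramification of $K$.

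\begin{theorem}\label{thm:chowla}
Let $n$ and $p$ be odd, assume $(*_k)$, and let $K$ be self-dual of odd rank. For each $d$ choose distinct $h_1,\dots,h_k\in V_d$. The $f\in V_d$ for which all $f+h_i$ are transversal have positive lower density. As $f$ runs through them and $d\to\infty$, the tuple
$$\big(\sgn(Y_{f+h_1},K),\dots,\sgn(Y_{f+h_k},K)\big)$$
becomes equidistributed in $\{\pm1\}^k$, uniformly in the $h_i$.
\end{theorem}

For large $d$, the sections with singular zero scheme form an irreducible hypersurface in $V_d$. We choose a reduced equation $\Delta$ for it over $\Fq$. For $X=\Pb^n$ this is the classical discriminant, up to a scalar.

\begin{theorem}\label{thm:disc}
Let $n\geq1$ be arbitrary, let $p$ be odd, and assume $(*_k)$. For each $d$ choose distinct $h_1,\dots,h_k\in V_d$. As $f$ runs through the elements of $V_d$ with $\prod_i\Delta(f+h_i)\neq0$ and $d\to\infty$, the tuple $(\Delta(f+h_1),\dots,\Delta(f+h_k))$ becomes equidistributed in $(\Fq^\times)^k$, uniformly in the $h_i$.
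\end{theorem}

These results are deduced in Section \ref{sec:equi} from one estimate for rank one local systems, Theorem \ref{thm:main}. That estimate also shows that the signs are asymptotically independent of the jets of $f$ at any finite set of points.

The principle of the proof is to keep a $1$-form fixed while the hypersurface moves. A section $f$ defines a twisted $1$-form $\nu(f)$, which does not change when we add suitable $p$-th powers to $f$. In the resulting linear family, singular points can only appear at the zeros of $\nu(f)$. Hence the epsilon factor becomes a product of Kummer characters, one for each zero. For $n=1$ this is the idea of \cite{SS1}, which builds on \cite{CCG}.

Two new problems appear for $n>1$. First, one has to control the zeros of $\nu(f)$ for most $f$ over the fixed field. We do this with a second order version of Poonen's sieve. Secondly, points of a higher-dimensional variety impose dependent conditions, so the relevant hyperplanes can be far from general position. Cohen--Dimca--Orlik \cite{CDO} prove vanishing theorems by moving one well-chosen hyperplane to infinity, and this device is applied to character sums in \cite{SS2}. We iterate it, choosing a new hyperplane on each stratum where it fails. The multiplication of sections guarantees that a good choice exists, and that the total loss is negligible.

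\medskip
\noindent\textit{Conventions.} From now on $p$ is odd and $\ell\neq p$. We fix an isomorphism $\Ql\simeq\mathbb{C}$. Cohomology is taken over $\Fb$. Random elements of finite sets are uniformly distributed, and $d$ is sufficiently large. Implied constants may depend on all data chosen before $d$, but not on $f$ or the $h_i$.

\section{Epsilon factors of hypersurfaces: the existing tools}

\subsection{Singular support and the sign character}

\begin{situation}\label{sit:C}
Let $C\subset T^*X$ be a closed conical subset of dimension $n$ containing the zero section. Let $X^\circ\subset X$ be a dense open subset over which $C$ equals the zero section. A section $f$ is \emph{transversal} at a geometric point $x$ unless $f(x)=0$ and $df(x)\in C$. We view $V_d$ as an affine space and let $U_d\subset V_d$ be the open subscheme of sections which are transversal everywhere.
\end{situation}

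\begin{definition}\label{def:char}
A \emph{character} on $U_d$ is a lisse $\Ql$-sheaf $\theta$ of rank one and of finite order prime to $p$. We write $\theta(f)$ for its Frobenius trace, and put $\theta(f)=0$ for $f\notin U_d$.

We say that $\theta$ is \emph{ramified at nodes} if the following holds over $\Fb$. Suppose that $f$ is transversal except at one point $z\in X^\circ$, where it has non-degenerate Hessian, and that $w(z)\neq0$. Then the pullback of $\theta$ along $\lambda\mapsto f+\lambda w$ is ramified at $\lambda=0$.
\end{definition}

Let $K\in D^b_c(X,\Ql)$. By its singular support we mean that of the reduction of a fixed integral model. It has dimension $n$ by Beilinson's theorem \cite[Theorem 1.3]{Bei}. Let $C$ be its union with the zero section, and shrink $X^\circ$ so that $K$ has lisse cohomology sheaves there. We need two properties, which pass from the reduction to $K$ by d\'evissage.
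\begin{enumerate}
\item[(S1)] Let $(f_\lambda)$ be a family of sections over a smooth base $M$, with zero scheme $\mathcal{Y}\subset X\times M$. Then $\mathcal{Y}\to M$ is locally acyclic relative to $K$ at all $(x,\lambda)$ where $f_\lambda$ is transversal. Indeed, near such a point $X\leftarrow\mathcal{Y}\to M$ is a $C$-transversal pair in the sense of \cite{Bei}.
\item[(S2)] If $f$ is transversal and $i\colon Y_f\to X$ is the inclusion, then $i^!K\simeq i^*K(-1)[-2]$ \cite[Proposition 8.13]{Sai17}.
\end{enumerate}

\begin{lemma-definition}\label{lem:sign}
Suppose that $DK\simeq K(\alpha)[2\beta]$.
\begin{enumerate}
\item[(a)] For $f\in U_d(\Fq)$ the number $\sgn(Y_f,K)=\varepsilon(Y_f,K)\,q^{(\alpha-1)\chi(Y_f,K)/2}$ equals $\pm1$.
\item[(b)] There is a character $\theta_K$ on $U_d$ with $\theta_K(f)=\sgn(Y_f,K)$.
\item[(c)] If $n$ and the rank of $K$ are odd, then $\theta_K$ is ramified at nodes.
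\end{enumerate}
\end{lemma-definition}

\begin{proof}
By (S2), the dual of $R\Gamma(Y_f,K)$ is an even shift of $R\Gamma(Y_f,K)(\alpha-1)$. Taking determinants gives (a), over every finite extension of $\Fq$.

By (S1) and properness, the groups $H^j(Y_f,K)$ form lisse sheaves on $U_d$. In particular $\chi=\chi(Y_f,K)$ is constant. Define $\theta_K$ as the inverse of the determinant of cohomology, twisted by the constant $(-1)^\chi q^{(\alpha-1)\chi/2}$. Its values on all Frobenius elements are $\pm1$, so its square is trivial by Chebotarev's theorem. This proves (b).

For (c), take $f,z,w$ as in Definition \ref{def:char}. Near $z$ the total space of the family $f+\lambda w$ is $X$, and $\lambda=-f/w$ has a non-degenerate critical point. By (S1) the vanishing cycles at $\lambda=0$ are supported at $z$, where they equal $K_z\otimes R\Phi(\Ql)_z$. By \cite[XV, 2.2.5]{SGA7}, $R\Phi(\Ql)_z$ is a line in degree $n-1$. Since $n$ is odd, inertia acts on it by the quadratic character. The rank of $K_z$ is odd, so inertia acts on the determinant of cohomology by this character too.
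\end{proof}

\begin{lemma}\label{lem:disc}
Let $C$ be the zero section and $\eta\neq1$ a character of $\Fq^\times$. The Kummer sheaf $\Lc_\eta(\Delta)$ is a character on $U_d$ which is ramified at nodes.
\end{lemma}

\begin{proof}
Take $f,z,w$ as in Definition \ref{def:char} and trivialise $\Oo(d)$ near $z$. \'Etale locally around $f$, every section has a unique critical point near $z$, and it is singular precisely if the critical value is zero. The derivative of the critical value in the direction $w$ is $w(z)\neq0$. Thus $\Delta(f+\lambda w)$ has a simple zero at $\lambda=0$.
\end{proof}

\subsection{Poonen's sieve}

We recall the tools of \cite{Poo} in the form we need. Put $\rho=\lfloor d/(p(n+2)^2)\rfloor$. Restriction from $V_d$ to a finite subscheme of degree at most $d+1$ is surjective \cite[Lemma 2.1]{Poo}. So for random $f\in V_d$:
\begin{enumerate}
\item[(J)] The $2$-jet of $f$ at a closed point of degree at most $\rho$ is uniformly distributed. The same holds for the restriction of $f$ to any fixed finite subscheme.
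\end{enumerate}
Points of larger degree are treated by adding $p$-th powers.

\begin{construction}\label{con:chart}
A \emph{chart} is an open subset $S=\{v\neq0\}\subset X$, where $v$ is a form divisible by a linear form $x_0$, together with \'etale coordinates $y_1,\dots,y_n$ on $S$ and a generator $\tau$ of $\Oo(a)|_S$ for some $a$. We write $\partial_i=\partial/\partial y_i$. For $d\equiv a\bmod p$, the \emph{local expression} of $f\in V_d$ is $F=f/(\tau x_0^{d-a})$.

Let $y'_1,\dots,y'_j\in\Oo(S)$. Choose $c$ such that all $y_i'\tau v^{pc}$ extend to $X$, and put $t=(d-a)/p-c\deg v$. If $f_0\in V_d$ and $s_1,\dots,s_j\in V_t$ are random and independent, then $f=f_0+\sum_i y_i'\tau(v^cs_i)^p$ is uniformly distributed in $V_d$. Its local expression is
\begin{equation}\label{eq:decouple}
F=F_0+\sum_{i=1}^j y_i'\,g_i^p,\qquad g_i=(v/x_0^{\deg v})^c\cdot s_i/x_0^t .
\end{equation}
\end{construction}

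We measure degrees in a fixed affine embedding of $S$. The degree of a closed subset is the sum of the degrees of its irreducible components.

\begin{lemma}[after {\cite[Lemma 2.6]{Poo}}]\label{lem:decouple}
Let $\Gamma\subset S\times\Ab^r$ be closed, of dimension less than $j$ and of degree $O(d)$. Let $\varphi_1,\dots,\varphi_j$ be functions on $S\times\Ab^r$ of degree $O(d)$, where $\varphi_i$ may depend on $g_1,\dots,g_{i-1}$. With probability $1-O(d^jq^{-\rho})$, the set $\Gamma\cap\{\varphi_1+g_1^p=\dots=\varphi_j+g_j^p=0\}$ lies over closed points of $S$ of degree less than $\rho$.
\end{lemma}

\begin{proof}
Call an irreducible closed subset \emph{large} unless it lies over a closed point of degree less than $\rho$. Consider the image in its function field of the polynomials of degree at most $i$ in the affine coordinates of $\{x_0\neq0\}$. These images grow strictly with $i$ until they fill the ring generated by the coordinates. For a large subset, the image of $x_0^{-t}V_t$ therefore has dimension at least $\rho$. As the $p$-th power map is additive and injective on a field, $\varphi_i+g_i^p$ vanishes on a given large subset with probability at most $q^{-\rho}$.

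Now choose $g_1,\dots,g_j$ in turn. By B\'ezout's theorem, the set cut out in $\Gamma$ by the first $i-1$ equations has $O(d^i)$ components. With probability $1-O(d^iq^{-\rho})$, the next equation vanishes identically on none of the large ones. The maximal dimension of a large component then drops at each step, and none is left at the end.
\end{proof}

\begin{proposition}\label{prop:density}
Suppose that $q>k$. There is $\delta>0$ such that, for large $d$ and all $h_1,\dots,h_k\in V_d$, the sections $f+h_1,\dots,f+h_k$ all lie in $U_d$ with probability at least $\delta$.
\end{proposition}

\begin{proof}
Let $x$ be a closed point of degree $r<\rho$. By (J), a random section fails to be transversal over $x$ with probability $\gamma_x=\#C_x(\mathbb{F}_{q^r})\,q^{-(n+1)r}\leq q^{-r}$. Since $\dim C=n$, we have $\sum_{\deg x=r}\gamma_x=O(q^{-r})$.

For points of degree at least $\rho$, cover $X$ by finitely many charts for each residue class of $d$ modulo $p$. Use \eqref{eq:decouple} with $(y'_i)=(y_1,\dots,y_n,1)$. Writing $\xi_i$ for the fibre coordinates of $T^*S=S\times\Ab^n$, apply Lemma \ref{lem:decouple} to $C|_S$ and the $n+1$ equations $\partial_iF-\xi_i=0$, $F=0$. It shows that transversality fails at some such point with probability $o(1)$.

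Each $f+h_i$ is uniformly distributed, and the jets of $f$ at the points of degree less than a fixed $R$ are independent. The probability in question is thus at least $\prod_x(1-k\gamma_x)-O(q^{-R})-o(1)$. The product is positive, and we take $R$ large.
\end{proof}

\section{Epsilon factors along a fixed $1$-form}

We first attach a $1$-form to each section and describe its zeros. We then prove the vanishing theorem for arrangements. The last subsection combines the two.

\subsection{The $1$-form of a hypersurface}

\begin{lemma-definition}\label{lem:nu}
Let $u\in V_a$, $a\geq1$, have smooth zero divisor $H$, and let $d\equiv a\bmod p$. Let $\nabla$ be the connection on $\Oo(d-a)$ for which $p$-th powers are flat. Then $\nu(f)=u\nabla(f/u)$ defines a linear map
$$\nu\colon V_d\to H^0(X,\Omega^1_X(\log H)(d))$$
which kills the sections $us^p$. We write $Z(f)$ for the zero scheme of $\nu(f)$.
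\end{lemma-definition}

\begin{proof}
Cover $X$ by charts of two kinds. A chart of the first kind is disjoint from $H$ and has $\tau=u$. There $\nu(f)$ is given by $dF$. A chart of the second kind has $\tau=x_0^a$ and $y_n=u/x_0^a$. There $\nu(f)$ is given by $dF-F\,dy_n/y_n$, which has a logarithmic pole.
\end{proof}

In either kind of chart, $Z(f)$ is defined by equations $D_1F=\dots=D_nF=0$. In the first kind we put $D_i=\partial_i$ and $y_i'=y_i$. In the second kind we do the same for $i<n$, and put $D_n=y_n\partial_n-1$ and $y_n'=-1$. With $F$ as in \eqref{eq:decouple}, we obtain the triangular system
\begin{equation}\label{eq:triangular}
D_jF=D_jF_0+\sum_{i<j}D_j(y_i')\,g_i^p+g_j^p .
\end{equation}

Fix a proper closed subset $B\subset X$ containing $H$. Let $\Gamma\subset X$ be the zero set of a non-zero form of degree $O(d)$. A geometric point of $Z(f)$ is \emph{regular} if it lies outside $B\cup\Gamma$ and $Z(f)$ is \'etale over $\Fq$ there. In a chart of the first kind, the last condition means that $J=\det(\partial_i\partial_jF)$ does not vanish.

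\begin{proposition}\label{prop:typical}
With probability $1-o(1)$, uniformly in $\Gamma$, the scheme $Z(f)$ is finite and has at least $\frac12\deg(X)\,d^n$ regular points.
\end{proposition}

\begin{proof}
Whenever $Z(f)$ is finite, its degree is
\begin{equation}\label{eq:chern}
\deg c_n\big(\Omega^1_X(\log H)(d)\big)=\deg(X)\,d^n+O(d^{n-1}).
\end{equation}
So it suffices to prove finiteness and to bound the contribution of the points which are not regular. Call a closed point of $Z(f)$ \emph{exceptional} if it lies in $B$ or $Z(f)$ is not \'etale there.

\emph{Points of degree at least $\rho$.} In a chart of the first kind, $J$ is not affected by the terms $y_ig_i^p$, so it depends only on $f_0$. A random symmetric $n\times n$ matrix over $\mathbb{F}_{q^r}$ is singular with probability at most $nq^{-r}$. Applying (J) at a point of degree $\rho$, and using $p\neq2$, we see that $J$ is a non-zero function with probability $1-o(1)$. In that case $S\cap(B\cup\Gamma\cup\{J=0\})$ has dimension less than $n$ and degree $O(d)$. We apply Lemma \ref{lem:decouple} to this set and the equations \eqref{eq:triangular}. In a chart of the second kind we apply it to $S\cap H$. Hence, with probability $1-o(1)$, all closed points of $Z(f)$ which are exceptional or lie in $\Gamma$ have degree less than $\rho$. The other points are isolated, so $Z(f)$ is then finite.

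\emph{Exceptional points of degree $r$ with $R\leq r<\rho$.} By (J), a given point of degree $r$ lies in $Z(f)$ with probability $q^{-nr}$. There are $O(q^{(n-1)r})$ such points in $B$. Each of the $O(q^{nr})$ others is exceptional with probability at most $nq^{-(n+1)r}$, since gradient and Hessian are independent. So an exceptional point in this range exists with probability $O(q^{-R})$.

\emph{Points of degree less than $R$.} These are finite in number, and we only need to bound their multiplicities.

\begin{claim}
For a fixed closed point $x$, we have $\lim_{M\to\infty}\limsup_{d\to\infty}\mathrm{Prob}(\mathrm{length}_x\,Z(f)>M)=0$.
\end{claim}

\begin{proof}
Let $(A,\mathfrak{m})$ be the completed local ring at $x$, with its Haar probability measure. The condition that $A/(D_1F,\dots,D_nF)$ has length greater than $M$ depends only on $F$ modulo $\mathfrak{m}^{M+2}$. By (J), it suffices to show that this length is finite for almost all $F\in A$.

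Write $F=F_0+\sum y_i'g_i^p$ with independent Haar distributed $F_0,g_1,\dots,g_n\in A$. Let $\mathfrak{p}\neq\mathfrak{m}$ be a minimal prime over $(D_1F,\dots,D_{j-1}F)$. By \eqref{eq:triangular}, the set of $g_j$ with $D_jF\in\mathfrak{p}$ is empty or a coset of $\mathfrak{p}$. It has measure zero because $A/\mathfrak{p}$ is infinite. Almost surely, each equation therefore lowers the dimension.
\end{proof}

\emph{Points of $\Gamma$ of degree less than $\rho$.} We have $\#\Gamma(\mathbb{F}_{q^r})=O(\min(q^{nr},dq^{(n-1)r}))$. The expected number of geometric points of $Z(f)\cap\Gamma$ in this range is thus $O(\sum_r\min(1,dq^{-r}))=O(\log d)$. By Markov's inequality there are at most $\sqrt d$ of them, with probability $1-o(1)$.

Given $\delta>0$, choose first $R$ and then $M$ large. With probability at least $1-\delta-o(1)$, the scheme $Z(f)$ is finite and its non-regular points contribute at most $\sqrt d+O_\delta(1)$ to \eqref{eq:chern}. As $\delta$ is arbitrary, the proposition follows.
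\end{proof}

\begin{lemma}\label{lem:bezout}
Let $f$ satisfy the conclusion of Proposition \ref{prop:typical}, and let $t\leq d/p$. No non-zero $g\in V_t\otimes\Fb$ vanishes at all regular points of $Z(f)$.
\end{lemma}

\begin{proof}
Choose $c$ such that $T_X(-\log H)(c)$ is globally generated. Pairing its sections with $\nu(f)$ gives a linear system in $V_{d+c}$ with finite base locus $Z(f)$. Hence $n-1$ general members cut out a finite subset of $\{g=0\}$. It contains $Z(f)\cap\{g=0\}$ and has at most $\deg(X)\,t\,(d+c)^{n-1}$ points. Since $p\geq3$, this is less than $\frac12\deg(X)\,d^n$ for large $d$.
\end{proof}

\subsection{Kummer sheaves on hyperplane arrangements}

In this subsection we work over $\Fb$.

\begin{situation}\label{sit:arr}
Let $E$ be a vector space of dimension $m+1$. Let $(l_i)_{i\in I}$ be a finite family of non-zero linear forms spanning $E^\vee$; repetitions are allowed. Let $\eta_i$ be finite order characters of the tame fundamental group of $\Gm$ with $\prod_i\eta_i=1$. On the complement $\Uc\subset\Pb(E)$ of the hyperplanes $l_i=0$ we consider
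$$\Lc=\bigotimes_{i\in I}\Lc_{\eta_i}(l_i/l_*).$$
Up to isomorphism, this does not depend on the choice of $*\in I$. We write $G$ for the extension of $\Lc$ by zero to $\Pb(E)$.
\end{situation}

An \emph{edge} is a non-zero intersection $E'$ of kernels of forms $l_i$; we include $E$ itself. Put $I(E')=\{i: l_i|_{E'}=0\}$, and let $\Uc_{E'}\subset\Pb(E')$ be the locus where the remaining forms are non-zero. These loci stratify $\Pb(E)$. We call $E'$ \emph{balanced} if $\prod_{i\in I(E')}\eta_i=1$. In that case the $(l_i|_{E'},\eta_i)$ with $i\notin I(E')$ are again as in Situation \ref{sit:arr}, and define a sheaf $\Lc_{E'}$ on $\Uc_{E'}$. We let $\exc(E')$ be the least integer $e\geq0$ such that
$$H^j_c(\Uc_{E'},\Lc_{E'})=0\quad\text{for all }j>\dim\Uc_{E'}+e.$$
Clearly $\exc(E')\leq\dim\Uc_{E'}$.

We shall use the following description of $G$ near the stratum of an arbitrary edge $E'$. Choose $*\notin I(E')$. The projection $\pi$ from the affine space $\{l_*=1\}$ to $Q=E/E'$ is affine-linear and surjective. On the open subset where $l_i\neq0$ for all $i\notin I(E')$, the fibre $\pi^{-1}(0)$ is $\Uc_{E'}$, and
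\begin{equation}\label{eq:local}
G\simeq\mathcal{M}\otimes\pi^*\mathcal{N}.
\end{equation}
Here $\mathcal{M}=\bigotimes_{i\notin I(E')}\Lc_{\eta_i}(l_i)$ is lisse, and $\mathcal{N}$ is the extension by zero of $\bigotimes_{i\in I(E')}\Lc_{\eta_i}(l_i)$ to $Q$.

\subsubsection{Vanishing}

\begin{definition}
Let $\kappa\geq1$. An index $i$ is \emph{$\kappa$-free} on an edge $E'$ if $\eta_i\neq1$ and $l_i|_{E'}$ is not a linear combination of $\kappa$ or fewer of the forms $l_j|_{E'}$ with $j\neq i$.
\end{definition}

The next lemma is a quantitative form of the argument of \cite{CDO}.

\begin{lemma}\label{lem:step}
Suppose that some index $0\in I$ is $\kappa$-free on $E$, and that $\exc(E)>0$. Then there is a balanced edge $E'$ of codimension at least $\kappa+1$ with $\exc(E)\leq\exc(E')+1$.
\end{lemma}

\begin{proof}
Let $H_0\subset\Pb(E)$ be the hyperplane $l_0=0$, let $\iota$ be the inclusion of its complement, and put $G'=R\iota_*\iota^*G$. By Artin's vanishing theorem, $H^j(\Pb(E),G')=0$ for $j>m$. Since $G=\iota_!\iota^*G$, the boundary map
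$$H^{j-1}(H_0,G')\to H^j_c(\Uc,\Lc)$$
is surjective for $j>m$. Take $j=m+\exc(E)$. Then $H^{j-1}_c(\Uc_{E'},G')\neq0$ for some edge $E'\subset\ker l_0$. Let $r$ be its codimension.

Let $\iota'$ be the inclusion of $\{l_0\neq0\}$ in $Q=E/E'$, put $\mathcal{N}'=R\iota'_*\iota'^*\mathcal{N}$, and let $\Phi$ be the stalk of $\mathcal{N}'$ at the origin. By \eqref{eq:local}, the projection formula and smooth base change,
$$G'|_{\Uc_{E'}}\simeq\mathcal{M}\otimes\Phi .$$
In particular $\Phi\neq0$. As $\iota'$ is affine, $\Phi$ lies in degrees at most $r$ \cite[XIV, 3.1]{SGA4}.

\begin{claim}
Let $\Gm$ act linearly on $Q$ so that each $l_i$, $i\in I(E')$, is an eigenvector, say of weight $a_i$. Then $\eta=\prod_{i\in I(E')}\eta_i^{a_i}$ is trivial.
\end{claim}

\begin{proof}
The pullback of $\mathcal{N}$ along the action map is $\Lc_\eta\boxtimes\mathcal{N}$. By smooth base change, the pullback of $\mathcal{N}'$ is $\Lc_\eta\boxtimes\mathcal{N}'$. On $\Gm\times\{0\}$ this says that $\Lc_\eta\otimes\Phi$ is constant. Since $\Phi\neq0$, we get $\eta=1$.
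\end{proof}

The scaling action shows that $E'$ is balanced. Next, $l_0$ lies in the span of the other $l_i$ with $i\in I(E')$. Otherwise we could give $l_0$ weight $1$ and the others weight $0$, and conclude that $\eta_0=1$. This span has dimension $r$, so $\kappa$-freeness forces $r\geq\kappa+1$. Finally, $\mathcal{M}$ restricts to $\Lc_{E'}$, and $H_c^{j-1}(\Uc_{E'},\Lc_{E'}\otimes\Phi)\neq0$ gives
$$j-1\leq (m-r)+\exc(E')+r.\qedhere$$
\end{proof}

\begin{theorem}\label{thm:vanishing}
Let $0\leq c\leq m$. Suppose that every edge of codimension less than $c$ has a $\kappa$-free index. Then
$$H^j_c(\Uc,\Lc)=0\quad\text{for }j>m+(m-c)+\Big\lceil\frac{c}{\kappa+1}\Big\rceil .$$
\end{theorem}

\begin{proof}
We construct balanced edges $E=E_0\supset E_1\supset\cdots$. If $E_s$ has codimension less than $c$ and $\exc(E_s)>0$, we apply Lemma \ref{lem:step} to the arrangement induced on $E_s$ and obtain $E_{s+1}$. Otherwise we stop, and then $\exc(E_s)\leq m-c$. Each step raises the codimension by at least $\kappa+1$, so we stop at some $s\leq\lceil c/(\kappa+1)\rceil$. We conclude by $\exc(E)\leq\exc(E_s)+s$.
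\end{proof}

\subsubsection{Betti numbers}

Bounds of the following kind are well known over $\mathbb{C}$; see also \cite{SS1,SS2}. We include a proof which works for all arrangements in characteristic $p$.

\begin{lemma}\label{lem:betti}
In Situation \ref{sit:arr} we have $\sum_j\dim H^j_c(\Uc,\Lc)\leq(m+1)\sum_{i\leq m}\binom{|I|}{i}$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Choose a hyperplane $P\subset\Pb(E)$ which contains $\Pb(E')$ for no edge $E'$. Near any point of $P\cap\Uc_{E'}$, the restriction of $\pi$ to $P$ is smooth. By \eqref{eq:local}, the inclusion $i$ of $P$ therefore satisfies $i^!G\simeq i^*G(-1)[-2]$. This gives an exact sequence
$$H^{j-2}_c(\Uc\cap P,\Lc)(-1)\to H^j_c(\Uc,\Lc)\to H^j(\Pb(E)\setminus P,G)\to H^{j-1}_c(\Uc\cap P,\Lc)(-1).$$
The third term vanishes for $j>m$ by Artin's theorem. It also vanishes for $j<m$, because its two neighbours do: $\Uc$ and $\Uc\cap P$ are smooth and affine. Its dimension for $j=m$ is thus $|\chi_c(\Uc\setminus P,\Lc)|$.

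Since $\Lc$ has order prime to $p$, this equals $|\chi_c(\Uc\setminus P)|$ \cite{Ill}. Now $\Uc\setminus P$ is the complement of at most $|I|$ hyperplanes in $\Ab^m$. Removing them one at a time gives $|\chi_c(\Uc\setminus P)|\leq\sum_{i\leq m}\binom{|I|}{i}$. The induction hypothesis for $\Uc\cap P$ finishes the proof.
\end{proof}

\subsection{Cancellation for a fixed $1$-form}

\begin{situation}\label{sit:coset}
We keep Situation \ref{sit:C} and the notation of Lemma-Definition \ref{lem:nu}. Let $b$ be a fixed non-zero form whose zero set $B$ contains $H$ and $X\setminus X^\circ$. Put
$$t=\frac{d-a}{p}-\deg b,\qquad W=\{u\,(bs)^p: s\in V_t\}\subset V_d .$$
This is a linear subspace of $\ker\nu$, of dimension
\begin{equation}\label{eq:m}
m=\dim V_t=\frac{\deg(X)\,d^n}{n!\,p^n}+O(d^{n-1}).
\end{equation}
Let $h_1,\dots,h_k\in V_d$ satisfy $\nu(h_1-h_i)\neq0$ for $i\geq2$. Let $\theta_1,\dots,\theta_k$ be characters on $U_d$, with $\theta_1$ ramified at nodes, and put $\Theta(f)=\prod_i\theta_i(f+h_i)$.
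\end{situation}

Pairing with vector fields as in Lemma \ref{lem:bezout}, we find a non-zero form of degree $O(d)$ whose zero set $\Gamma$ contains $Z(h_1-h_i)$ for all $i\geq2$. We call $f\in V_d$ \emph{typical} if all $Z(f+h_i)$ are finite and $Z(f+h_1)$ has at least $\frac12\deg(X)\,d^n$ regular points with respect to $B$ and $\Gamma$. This condition depends only on the coset $f+W$.

\begin{proposition}\label{prop:coset}
Uniformly in the $h_i$, the $\theta_i$ and typical $f$, we have
$$\Big|\sum_{w\in W}\Theta(f+w)\Big|\leq\big(\ee\, k\, n!\,p^n\sqrt q+o(1)\big)^m .$$
\end{proposition}

\begin{proof}
We view $W$ as an affine space. Its $\Fb$-points are the sections $u(bs)^p$ with $s\in V_t\otimes\Fb$. They vanish to order at least two along $B$, so they do not affect transversality there. We may therefore assume that all $f+h_i$ are transversal along $B$, as the sum is zero otherwise.

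At a point $z\notin B$, the section $f+h_i+w$ fails to be transversal precisely if $z\in Z(f+h_i)$ and
\begin{equation}\label{eq:hyperplane}
(f+h_i)(z)+w(z)=0.
\end{equation}
This is an affine hyperplane in $W_{\Fb}$, and we call $z$ its \emph{label}. The hyperplane determines its label, because $V_t$ separates points. Let $\Uc$ be the complement of all these hyperplanes. It is defined over $\Fq$, and our sum is the sum over $\Uc(\Fq)$ of the traces of
$$\Lc=\bigotimes_i\,(w\mapsto f+h_i+w)^*\theta_i .$$

Put $E=\Fb\oplus W_{\Fb}$, with first coordinate $l_\infty$. Let $(l_j)_{j\in I}$ consist of $l_\infty$ and one homogenised equation for each of the distinct hyperplanes \eqref{eq:hyperplane}. The variety $\Uc_{\Fb}$ has trivial Picard group, and its units are generated by constants and the $l_j/l_\infty$. As $\Lc$ has order prime to $p$, Kummer theory gives a factorisation
$$\Lc\simeq\bigotimes_{j\neq\infty}\Lc_{\eta_j}(l_j/l_\infty)$$
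over $\Fb$. We put $\eta_\infty=\prod_{j\neq\infty}\eta_j^{-1}$. By Lemma \ref{lem:bezout} the $l_j$ span $E^\vee$, so we are in Situation \ref{sit:arr}.

\begin{claim}\label{claim:label}
A regular point $z$ of $Z(f+h_1)$ is the label of exactly one index $j(z)$, and $\eta_{j(z)}\neq1$.
\end{claim}

\begin{proof}
Since $z\notin\Gamma$, it lies in no $Z(f+h_i)$ with $i\geq2$. This proves uniqueness. Let $w_0$ lie on this hyperplane and on no other. Then $f+h_i+w_0\in U_d$ for $i\geq2$. The section $f+h_1+w_0$ is transversal except at $z\in X^\circ$. Its Hessian there is that of $f+h_1$, so it is non-degenerate. Since $\theta_1$ is ramified at nodes, $\Lc$ is ramified on a line crossing the hyperplane at $w_0$.
\end{proof}

\begin{claim}
Put $\kappa=\lfloor\sqrt d\rfloor$ and $c=\dim V_{t-\kappa}$. Every edge $E'$ of codimension less than $c$ has a $\kappa$-free index.
\end{claim}

\begin{proof}
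The edge is cut out by fewer than $c$ of the forms $l_j$. So there is a non-zero $g\in V_{t-\kappa}\otimes\Fb$ vanishing at all their labels. By Lemma \ref{lem:bezout}, there is a regular point $z$ of $Z(f+h_1)$ with $g(z)\neq0$. We show that $j(z)$ is $\kappa$-free on $E'$.

Take at most $\kappa$ indices different from $j(z)$. By Claim \ref{claim:label}, each of them is $\infty$ or has a label different from $z$. Choose a product $g'$ of $\kappa$ linear forms on $\Pb^N$ which vanishes at these labels but not at $z$. The vector $(0,u(bgg')^p)$ lies in $E'$. It is killed by the chosen forms, but not by $l_{j(z)}$.
\end{proof}

Both $m-c$ and $c/(\kappa+1)$ are $O(d^{n-1/2})$. By Theorem \ref{thm:vanishing}, $H^j_c(\Uc,\Lc)$ vanishes for $j>m+o(m)$. By \eqref{eq:chern} and \eqref{eq:m}, we have $|I|\leq(k\,n!\,p^n+o(1))\,m$. Lemma \ref{lem:betti} and the inequality $\sum_{i\leq m}\binom Li\leq(\ee L/m)^m$, valid for $L\geq m$, give
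$$\sum_j\dim H^j_c(\Uc,\Lc)\leq(\ee\,k\,n!\,p^n+o(1))^m .$$
The sheaf $\Lc$ has finite order, so the Frobenius eigenvalues on $H^j_c$ have absolute value at most $q^{j/2}$ \cite[3.3.4]{Del}. The trace formula now gives the estimate.
\end{proof}

\section{Equidistribution}\label{sec:equi}

It remains to sum over all cosets.

\begin{theorem}\label{thm:main}
In Situation \ref{sit:C} assume $(*_k)$, and fix a closed subscheme $\Sigma\subsetneq X$. For each $d$, let $h_1,\dots,h_k\in V_d$ be distinct, let $\theta_1,\dots,\theta_k$ be characters on $U_d$ with $\theta_1$ ramified at nodes, and let $\phi$ be a function on $H^0(\Sigma,\Oo(d))$ with $|\phi|\leq1$. Then, uniformly in these choices,
$$\lim_{d\to\infty}\frac{1}{\#V_d}\sum_{f\in V_d}\phi(f|_\Sigma)\prod_{i=1}^k\theta_i(f+h_i)=0.$$
\end{theorem}

\begin{proof}
We may restrict $d$ to one residue class modulo $p$. By \cite[Theorem 1.1]{Poo}, a positive proportion of the sections of any large degree have smooth zero divisor. So we can fix $a$ in this class and $u_1,\dots,u_k\in V_a$ with distinct smooth zero divisors. Fix also a non-zero form $b$ vanishing on these divisors, on $X\setminus X^\circ$, and on the scheme $\Sigma$.

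Let $h\in V_d$ be non-zero. If $\nabla(h/u_j)=0$, then $h/u_j$ is the $p$-th power of a rational section. This can happen for at most one $j$, since for $j\neq j'$ the divisor of $u_j/u_{j'}$ is not divisible by $p$. There are only $k-1$ differences $h_1-h_i$ with $i\geq2$. Hence for some $u\in\{u_1,\dots,u_k\}$ we are in Situation \ref{sit:coset}. As $u$ ranges over a fixed finite set, all previous estimates remain uniform.

Proposition \ref{prop:typical}, applied to each $f+h_i$, shows that a proportion $1-o(1)$ of the cosets of $W$ is typical. The function $\phi(f|_\Sigma)$ is constant on each coset. By Proposition \ref{prop:coset}, the average over a typical coset has absolute value at most
$$\Big(\frac{\ee\,k\,n!\,p^n}{\sqrt q}+o(1)\Big)^m ,$$
which tends to zero by $(*_k)$. The other cosets contribute $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:sign}, \ref{thm:chowla} and \ref{thm:disc}]
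By Proposition \ref{prop:density}, the set of $f$ with all $f+h_i\in U_d$ has density bounded below, uniformly in the $h_i$. It is therefore enough to show that every non-trivial character of $\{\pm1\}^k$, respectively of $(\Fq^\times)^k$, sums to $o(\#V_d)$ over the tuples in question. After renumbering, its first component is non-trivial.

For Theorem \ref{thm:chowla} we apply Theorem \ref{thm:main} with $\phi=1$, with $\theta_1=\theta_K$, and with each other $\theta_i$ equal to $\theta_K$ or trivial. This is allowed by Lemma-Definition \ref{lem:sign}. For Theorem \ref{thm:disc} we use the Kummer sheaves of Lemma \ref{lem:disc}. Theorem \ref{thm:sign} is the case $k=1$, $K=\Ql$ of Theorem \ref{thm:chowla}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:NL}]
For a smooth surface $Y\subset\Pb^3$ we have $\sgn(Y)=\det(-F\mid H^2(Y,\Ql(1)))$. Frobenius is an isometry of this space, so its eigenvalues other than $\pm1$ come in inverse pairs. Hence $\sgn(Y)=(-1)^r$, where $r$ is the multiplicity of the eigenvalue $1$, that is, the order of the pole at $1/q$. The first assertion is thus Theorem \ref{thm:sign}. The hyperplane class gives $r\geq1$, so $r\geq2$ if $r$ is even. If the Brauer group is finite, then $r$ equals the Picard number \cite[Theorem 5.2]{Tat}.
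\end{proof}

The assumption on the rank in Theorem \ref{thm:chowla} cannot simply be dropped, as $K=\Ql\oplus\Ql$ shows. The hypothesis $(*_k)$ is used to make $q^{m/2}$ beat the Betti numbers, and it excludes prime fields. We expect Theorem \ref{thm:sign} to hold for every $q$, including even $q$, but our argument does not prove this.

\appendix

\section{Notation}

\begin{tabular}{p{2.4cm}p{12cm}}
$X$, $n$ & smooth, geometrically connected, projective variety over $\Fq$, and its dimension\\
$V_d$, $Y_f$ & $H^0(X,\Oo(d))$, and the zero scheme of $f\in V_d$\\
$C$, $X^\circ$, $U_d$ & see Situation \ref{sit:C}\\
$\sgn$, $\theta_K$ & sign of the functional equation and its character, see Lemma-Definition \ref{lem:sign}\\
$\Delta$ & discriminant\\
$\rho$ & $\lfloor d/(p(n+2)^2)\rfloor$, the cut-off in the sieve\\
$\nu(f)$, $Z(f)$ & $1$-form of $f$ and its zero scheme, see Lemma-Definition \ref{lem:nu}\\
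$B$, $W$, $m$ & see Situation \ref{sit:coset}\\
$\Lc_\eta$ & Kummer sheaf of a character $\eta$\\
$\Uc$, $\Lc$, $G$ & see Situation \ref{sit:arr}\\
$\exc(E')$ & number of degrees by which $H^*_c(\Uc_{E'},\Lc_{E'})$ extends above the middle
\end{tabular}

\end{document}
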